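\documentclass[10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,paralist,dsfont}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dn}{\mathrm{d}}
\newcommand{\dff}{\mathrm{D}}
\newcommand{\ent}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathbf{W}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\flow}{\mathsf{S}}
\newcommand{\Id}{\mathds{1}}
\newcommand{\tT}{\mathrm{T}}
\newcommand{\inn}[1]{\mathrm{int}(#1)}
\newcommand{\zref}{\bar z}

\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{cor}[definition]{Corollary}

\begin{document}

\begin{abstract}
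We consider systems of diffusion equations in one space dimension that are gradient flows of an internal energy for a mobility matrix $\M$. Geodesic convexity of the energy is rarely available for such systems. We show that global regularity only requires it for some other mobility $\M_0$ with $\M_0\le\M\le\kappa\M_0$ and $\kappa<7+4\sqrt3$. The proof rests on a monotonicity formula that combines the energy with the transport distance of $\M_0$. As an application, the Maxwell--Stefan equations for any number of species have global smooth solutions for large data if the binary diffusivities differ by a factor less than $7+4\sqrt3$. In the last part we prove that the constant is optimal: singularities are absent from all gradient flows of uniformly convex energies with $\Id\le\M\le\kappa\Id$ if and only if $\kappa\le7+4\sqrt3$.
\end{abstract}

\title[Geodesic convexity and a sharp regularity threshold]{Geodesic convexity and a sharp regularity threshold for systems of diffusion equations}
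\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{The evolution system and the role of convexity}
We study the regularity of solutions to the cross-diffusion system
\begin{align}\label{eq:pde}
\partial_t\mu=\partial_x\big[\M(\mu)\,\partial_x\nabla f(\mu)\big],\qquad t>0,\ x\in\Omega,
\end{align}
where $\Omega$ is the real line or the circle. The unknown $\mu$ takes values in a closed convex set $S\subset\R^n$, the \emph{mobility} $\M$ is symmetric and positive definite in the interior of $S$, and $f$ is uniformly convex.

Building on the scalar theory in \cite{DNS}, Zinsl and Matthes \cite{ZM} attached a transport distance $\W_\M$ to concave mobility matrices, for which \eqref{eq:pde} is formally the gradient flow of
\begin{align*}
\ent(\mu)=\int_\Omega f(\mu)\dd x .
\end{align*}
They also found a pointwise criterion for geodesic convexity of $\ent$, the \emph{multi-component McCann condition}. It makes the flow contractive, but coupled systems seldom satisfy it, see \cite[Section 5.3]{ZM} and \cite{BMZ}. Without it, the general theory provides global weak solutions \cite{ZM,J15}, classical solutions for short times \cite{Amann}, partial regularity \cite{BRZ} and weak--strong uniqueness \cite{GHJ}. It does not say when classical solutions persist; see \cite{J17} for a discussion of the regularity problem.

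Our main point is that persistence does not require convexity with respect to $\W_\M$. It suffices that $\ent$ be geodesically convex for a \emph{reference mobility} $\M_0$ such that
\begin{align}\label{eq:comp}
\M_0(z)\le\M(z)\le\kappa\,\M_0(z)\qquad\text{for all }z\in\inn S,
\end{align}
with $\kappa$ below the universal threshold
\begin{align*}
\kappa_*:=7+4\sqrt3=13.928\ldots
\end{align*}
More precisely:
\begin{itemize}
\item for every $\kappa$, we derive a monotonicity formula for \eqref{eq:pde} (Theorem \ref{thm:mono});
\item for uniformly parabolic systems with $\kappa<\kappa_*$, we obtain global smooth solutions for all data of finite energy (Theorem \ref{thm:global});
\item for every $\kappa>\kappa_*$, we construct such a system with $\M_0=\Id$ and a bounded smooth solution that becomes discontinuous in finite time (Theorem \ref{thm:sharp}).
\end{itemize}
The number of components is arbitrary, and $\M$ need not be concave.

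\subsection{A monotonicity formula}
Measured in the metric of $\M_0$, the velocity in \eqref{eq:pde} deviates from the direction of steepest descent by an angle whose cosine is at least
\begin{align}\label{eq:alpha}
\alpha:=\frac{2\sqrt\kappa}{1+\kappa}.
\end{align}
The value $\kappa_*$ corresponds to $\alpha=\frac12$, that is, to sixty degrees. Let $\W$ be the transport distance of $\M_0$. We prove that
\begin{align*}
\tau\longmapsto\frac1{\tau^\alpha}\Big[(1+\kappa)\big(\ent(\mu(T-\tau))-\ent(\mu(T))\big)-\frac1\tau\W^2\big(\mu(T-\tau),\mu(T)\big)\Big]
\end{align*}
is nondecreasing. As a consequence, the energy is $\alpha$-H\"older continuous in time, with a bound that involves no derivatives of $\M$ or $f$.

The proof compares the \emph{time-reversed} solution with the gradient flow of $\M_0$ run at speed $\sqrt\kappa$. For the latter flow we use the Eulerian calculus of \cite{OW,DS}, which was carried over to systems in \cite{LM,ZM}. The weights in the formula were found by optimizing over combinations of convexity inequalities, as in the multiplier method of Zames and Falb \cite{ZF}.

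\subsection{Global regularity}
By an argument that goes back to Leray \cite{Leray}, a singularity at time $T$ must dissipate an energy of order $\tau^{1/2}$ during $(T-\tau,T)$. The monotonicity formula excludes this if $\alpha>\frac12$. Two choices of $\M_0$ are of particular interest.

If $\M_0$ is constant, then every convex $f$ satisfies the McCann condition. For $\kappa=1$ the dissipation is nonincreasing, and regularity follows by the classical device of differentiating in time, cf.\ \cite{NS}. For $\kappa>1$, the closest earlier results are the conditions of Cordes type due to Koshelev \cite{Kosh} and Kalita \cite{Kal}. These restrict the spread of the eigenvalues of the whole diffusion matrix. Our condition concerns the mobility alone, and the diffusion matrix $\M\nabla^2f$ may be arbitrarily ill-conditioned.

If $\M_0$ is the volume filling mobility of \cite[Section 3.3]{ZM} and $f$ is the Boltzmann entropy, then \eqref{eq:comp} covers the Maxwell--Stefan equations, with $\kappa$ the ratio of the largest to the smallest binary diffusivity. For this system, global weak solutions were constructed in \cite{JS}, and classical solutions for short times or near equilibrium in \cite{Bothe,HMPW}. For a related system with nearly equal coefficients, see \cite{BBEP}. Corollary \ref{cor:MS} gives global smooth solutions without any restriction on the size of the data.

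\subsection{Optimality of the threshold}
Singularities that arise from smooth data were found for parabolic systems by Star\'a and John \cite{SJ} in dimensions three and higher, and by Mooney \cite{Mooney} in the plane. On the line, Auscher, Egert and Kosmala \cite{AEK} recently gave examples for linear equations with complex coefficients. Here we need a singular solution that is driven by a convex energy and whose mobility satisfies \eqref{eq:comp} with $\kappa$ arbitrarily close to $\kappa_*$.

As in Tao's work on wave systems \cite{Tao}, and in the quasilinear example of \cite{Mooney}, we first construct a map with a scaling symmetry and read off the equation afterwards. On each line $x=\mathrm{const}$, rapidly oscillating components follow a trajectory that is almost extremal for the monotonicity formula. Their energy density behaves like $(|t|/x^2)^\gamma$ near $x=0$, with $\gamma>\alpha$. If $\gamma<\frac12$, this is integrable, and the singularity on $\{x=0,\ t<0\}$ can be removed at negligible cost.

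For constant $\M_0$ we also settle the borderline case $\kappa=\kappa_*$, which is regular. We do not decide it for general $\M_0$, and we do not claim that $\kappa_*$ is optimal within the Maxwell--Stefan family.

\subsection{Plan of the paper}
Section \ref{sec:pre} contains the hypotheses and the local theory, and Section \ref{sec:ex} gives examples. The monotonicity formula is proved in Section \ref{sec:mono} and applied in Section \ref{sec:global}. Section \ref{sec:sharp} is devoted to the singular solution.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation and hypotheses}
Let $\Omega=\R$ or $\Omega=\R/2\pi\Z$. We write $\|\cdot\|$ for the $L^2$ norm and $H^\infty=\bigcap_kH^k(\Omega;\R^n)$. Subscripts $t$ and $x$ denote partial derivatives, and $\dff\M[\zeta]$ is the derivative of $\M$ in direction $\zeta\in\R^n$.

The state space is a polyhedron $S=\bigcap_i\{\ell_i\ge0\}$ with nonempty interior, given by finitely many nonconstant affine functions $\ell_i$. The case $S=\R^n$ is included. We fix $\zref\in\inn S$ and assume:
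\begin{itemize}
\item[(F)] $f$ is continuous on $S$ and smooth on $\inn S$, with $\nabla^2f\ge c_f\Id$ for some $c_f>0$.
\end{itemize}
After subtracting an affine function, $f(\zref)=0$ and $\nabla f(\zref)=0$. Then $\ent(\mu)\ge\frac{c_f}2\|\mu-\zref\|^2$.

\begin{definition}[Admissible and reference mobilities]
A smooth field $\M$ of symmetric positive definite matrices on $\inn S$ is \emph{admissible} if the diffusion matrix $\bL:=\M\nabla^2f$ has the following properties.
\begin{itemize}
\item[(P1)] $\bL$ extends smoothly to a neighbourhood of $S$. On $S$, both $\bL$ and $\dff\bL$ are bounded, and the eigenvalues of $\bL$ are at least $c_L>0$.
\item[(P2)] For each $i$, one has $\nabla\ell_i^\tT\bL=a_i\nabla\ell_i^\tT+\ell_ib_i^\tT$ with smooth $a_i:S\to(0,\infty)$ and $b_i:S\to\R^n$.
\end{itemize}
An admissible $\M_0$, with diffusion matrix $\bL_0$, is a \emph{reference mobility} if
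\begin{align}\label{eq:mccann}
Q:=\beta^\tT\bL_0\omega+v^\tT\dff\bL_0[\zeta]\omega-v^\tT\dff\bL_0[\omega]\zeta-\beta^\tT\dff\M_0[\bL_0\zeta]v-\tfrac12v^\tT\dff^2\M_0[\zeta,\bL_0\zeta]v\ge0
\end{align}
on $\inn S$ for all $v,\zeta,\beta\in\R^n$, where $\omega:=\dff\M_0[\zeta]v+\M_0\beta$.
\end{definition}

Condition (P1) is uniform parabolicity in the sense of Petrovskii; the mobility itself may degenerate on $\partial S$. Condition (P2) keeps solutions inside $S$ and is void for $S=\R^n$. Inequality \eqref{eq:mccann} is the multi-component McCann condition of \cite[Section 5.3]{ZM}.

A state $\mu\in\zref+H^\infty$ with values in $\inn S$ is called \emph{regular}. A \emph{classical solution} is a smooth curve in $\zref+H^\infty$ of regular states that satisfies \eqref{eq:pde}. A \emph{weak solution} is an $S$-valued distributional solution of $\mu_t=(\bL(\mu)\mu_x)_x$ with $\mu-\zref\in L^2_{\rm loc}([0,\infty);H^1)$. It is continuous in time with values in $\zref+L^2$.

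We abbreviate $p:=\nabla f(\mu)$. Since $(\nabla^2f)^{1/2}\M(\nabla^2f)^{1/2}$ is similar to $\bL$, classical solutions satisfy
\begin{align}\label{eq:diss}
-\frac{\dn}{\dn t}\ent(\mu)=\int_\Omega p_x^\tT\M(\mu)p_x\dd x\ge c_Lc_f\|\mu_x\|^2 .
\end{align}

\subsection{Local theory}
The following facts are standard. Details are given in Appendix \ref{app}.

\begin{lemma}[Short-time solutions]\label{lem:local}
Let $\M$ be admissible. Every regular datum $\mu^0$ launches a unique maximal classical solution on an interval $[0,T_*)$, which depends smoothly on parameters in $\mu^0$. There are functions $Y_k(t)$, $k\ge1$, comparable to $\|\partial_x^k\mu(t)\|^2$, such that the following holds.
\begin{enumerate}[(a)]
\item One has $\|\mu_x\|_\infty^4\le CY_1Y_2$ and
\begin{align}
Y_1'+\tfrac14\|\mu_{xx}\|^2&\le CY_1^3,\label{eq:leray}\\
Y_k'+\tfrac12\|\partial_x^{k+1}\mu\|^2&\le C_k\sum_{j=1}^k\|\mu_x\|_\infty^{2j}\,Y_{k+1-j}.\label{eq:higher}
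\end{align}
The comparability constants and $C$ depend only on the bounds in (P1). The $C_k$ depend also on bounds for the higher derivatives of $\bL$ on the range of $\mu$.
\item If $Y_1\le A$ on $[t_0,t_1)$, then each $Y_k$ is bounded on $[t_0+\delta,t_1)$ in terms of $A$, $\delta>0$, $t_1-t_0$ and the constants in (a).
\item If $T_*<\infty$, then $Y_1$ is unbounded near $T_*$.
\end{enumerate}
\end{lemma}

\subsection{Extension of convex functions}
The gluing step in the next proof is taken from Ghomi \cite{Ghomi}.

\begin{lemma}[Convex extension]\label{lem:ext}
Let $N$ be a compact subset of a Riemannian manifold with distance $d$, and let $N'\subset\inn N$ be compact. Let $F$ be a real function and $\mu,p$ be $\R^n$-valued functions, all smooth near $N$, such that for some $c>0$
\begin{align}\label{eq:breg}
F(q)-F(q')-p(q')\cdot\big(\mu(q)-\mu(q')\big)\ge c\,d(q,q')^2\qquad\text{for all }q,q'\in N.
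\end{align}
Then there is a smooth uniformly convex $f:\R^n\to\R$, with bounded derivatives of all orders $\ge2$, such that $\nabla f\circ\mu=p$ on $N'$.
\end{lemma}

\begin{proof}
For small $\eps>0$, put
\begin{align*}
g(z):=\max_{q'\in N}\big\{F(q')+p(q')\cdot(z-\mu(q'))+\eps|z-\mu(q')|^2\big\}.
\end{align*}
The function $g-\eps|z|^2$ is convex and globally Lipschitz. If $z=\mu(q)$ with $q\in N'$, the expression in braces is at most $F(q)-\frac c2d(q,q')^2$, with equality at $q'=q$. So the maximizer is unique, interior and nondegenerate. By the implicit function theorem, $g$ is smooth in a neighbourhood $O$ of $\mu(N')$, and $\nabla g\circ\mu=p$ on $N'$. Let $\chi\in C_c^\infty(O)$ equal one near $\mu(N')$, and let $g_\delta$ be a mollification of $g$. Then $\nabla^2g_\delta\ge2\eps\Id$, and $\chi(g-g_\delta)\to0$ in $C^2$. Hence $f:=g_\delta+\chi(g-g_\delta)$ has the required properties for small $\delta$.
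\end{proof}

\section{Examples of reference mobilities}\label{sec:ex}

\subsection{Constant mobilities}\label{ssec:const}
Let $S=\R^n$, and let $f$ be uniformly convex with bounded derivatives of all orders $\ge2$. If $\M_0$ is constant, then $\dff\bL_0[\zeta]\omega=\dff\bL_0[\omega]\zeta$, so $Q=\omega^\tT\nabla^2f\,\omega\ge0$. Thus $\M_0$ is a reference mobility.

We denote by $\mathcal G_\kappa$ the class of all systems \eqref{eq:pde}, with any $n$, in which $f$ is of this kind, $\M$ has bounded derivatives of all orders, and $\Id\le\M\le\kappa\Id$. All these mobilities are admissible.

\subsection{Induced mobilities}\label{ssec:ind}
If $\M_0=(\nabla^2f)^{-1}$, then $\bL_0=\Id$ and $Q=\beta^\tT\M_0\beta-\frac12v^\tT\dff^2\M_0[\zeta,\zeta]v$. So $\M_0$ is a reference mobility whenever it is concave, as in \cite[Section 5.2]{ZM}. In this case \eqref{eq:comp} says that the eigenvalues of $\bL$ lie in $[1,\kappa]$.

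On the simplex $S=\{z_0,z_1,\dots,z_n\ge0\}$, where $z_0:=1-z_1-\dots-z_n$, the Boltzmann entropy $f=\sum_{i=0}^nz_i\log z_i$ induces the concave mobility $\M_0=\operatorname{diag}(z_1,\dots,z_n)-zz^\tT$.

\subsection{The Maxwell--Stefan system}\label{ssec:MS}
Given binary diffusivities $d_{ij}=d_{ji}>0$, the molar fractions $\mu_0,\dots,\mu_n$ of a mixture obey
\begin{align}\label{eq:MS}
\partial_t\mu_i=\partial_xJ_i,\qquad\partial_x\mu_i=\sum_{j=0}^n\frac{\mu_jJ_i-\mu_iJ_j}{d_{ij}}=:(\mathbf A(\mu)J)_i,\qquad\sum_{i=0}^nJ_i=0 .
\end{align}
Rescale time so that $1\le d_{ij}\le\kappa$. The diagonal values do not enter, and we set $d_{ii}=1$. We identify $\R^n$ with the hyperplane $\sum_iJ_i=0$, which $\mathbf A(z)$ maps to itself. With $f$ the Boltzmann entropy,
\begin{align*}
\tilde J^\tT\nabla^2f\,\mathbf AJ=\sum_{i=0}^n\frac{\tilde J_i(\mathbf AJ)_i}{z_i}=\sum_{i<j}\frac{z_iz_j}{d_{ij}}\Big(\frac{\tilde J_i}{z_i}-\frac{\tilde J_j}{z_j}\Big)\Big(\frac{J_i}{z_i}-\frac{J_j}{z_j}\Big).
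\end{align*}
If all $d_{ij}$ equal one, then $\mathbf A=\Id$ and this form is $\M_0^{-1}$. Therefore $\M:=(\nabla^2f\,\mathbf A)^{-1}$ is symmetric and satisfies \eqref{eq:comp}, and \eqref{eq:MS} is \eqref{eq:pde} with $\bL=\mathbf A^{-1}$. The eigenvalues of the polynomial matrix $\mathbf A$ lie in $[1/\kappa,1]$ on $\inn S$, hence on $S$. This gives (P1). Property (P2) follows from
\begin{align*}
J_i=\Big(\sum_j\frac{\mu_j}{d_{ij}}\Big)^{-1}\Big(\partial_x\mu_i+\mu_i\sum_j\frac{J_j}{d_{ij}}\Big).
\end{align*}

\section{Geodesic convexity and monotonicity}\label{sec:mono}
In this section, $\M_0$ is a reference mobility.

\subsection{The reference flow}
Fix a regular state $\mu^*$. We describe other states by \emph{potentials}: let $\mathcal X$ be the convex set of all $V\in H^\infty$ for which $\mu=\mu^*+V_x$ is regular, and write $\ent(V)$ for $\ent(\mu)$. Put
\begin{align*}
\|w\|_V^2:=\int_\Omega w^\tT\M_0(\mu)^{-1}w\dd x,\qquad\W(V^0,V^1)^2:=\inf\int_0^1\|\partial_\theta V^\theta\|_{V^\theta}^2\dd\theta,
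\end{align*}
where the infimum runs over smooth paths in $\mathcal X$ from $V^0$ to $V^1$. By reparametrization, $\W$ is also the infimum of the lengths, so it satisfies the triangle inequality. On the line, this is the formula that defines $\W_{\M_0}$ in \cite{ZM}, restricted to smooth paths. We shall not need geodesics. In terms of potentials, the \emph{reference flow} $h\mapsto\flow^hV$ is given by $\partial_hV=\bL_0(\mu)\mu_x=\M_0(\mu)p_x$.

\begin{prop}[Evolution variational inequality]\label{prop:evi}
The reference flow exists on $\mathcal X$ for all $h\ge0$, and
\begin{align}\label{eq:evi}
\tfrac12\W(\flow^hV,0)^2-\tfrac12\W(V,0)^2\le\int_0^h\big[\ent(0)-\ent(\flow^{h'}V)\big]\dd h' .
\end{align}
\end{prop}

\begin{proof}
We follow \cite{DS,ZM}. Consider a smooth family $V(\theta,h)$ with $\partial_hV=\lambda(\theta)\bL_0(\mu)\mu_x$. Put $w=\partial_\theta V$, $v=\M_0(\mu)^{-1}w$, $\zeta=\mu_x$ and $\beta=v_x$. Then $\partial_\theta\mu=w_x=\omega$, and
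\begin{align*}
\tfrac12\partial_h\|w\|_V^2=\lambda'\int_\Omega w\cdot p_x\dd x+\lambda\int_\Omega\Big(v^\tT\dff\bL_0[\omega]\zeta+v^\tT\bL_0\omega_x-\tfrac12v^\tT\dff\M_0[(\bL_0\zeta)_x]v\Big)\dd x .
\end{align*}
Integration by parts in the first term and in the last two terms gives
\begin{align}\label{eq:euler}
\tfrac12\partial_h\|w\|_V^2=-\lambda'(\theta)\,\partial_\theta\ent(V)-\lambda(\theta)\int_\Omega Q\dd x .
\end{align}
First take $\lambda=1$ and the family $\flow^{\theta+h}V$. Then $\|w\|_V^2$ is the dissipation of the reference flow, which is therefore nonincreasing. By \eqref{eq:diss} and Lemma \ref{lem:local}(c), the flow is global.

Next take $\lambda(\theta)=\theta$ and the family $\flow^{\theta h}V^\theta$, where $V^\theta$ is a smooth path from $0$ to $V$. For fixed $h$, this is a path from $0$ to $\flow^hV$. Integrating \eqref{eq:euler} in $\theta$ and $h$ and taking the infimum over all paths yields \eqref{eq:evi}.
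\end{proof}

\subsection{The monotonicity formula}
Let $\M$ be admissible and satisfy \eqref{eq:comp}, and let $\mu$ be a classical solution of \eqref{eq:pde} on $[0,T]$. Choose $\mu^*=\mu(T)$. Then $\mu(T-\tau)$ has the potential $V(\tau):=-\int_{T-\tau}^T\M(\mu)p_x\dd t$. We set
\begin{align*}
e(\tau):=\ent(\mu(T-\tau))-\ent(\mu(T)),\qquad W(\tau):=\W(V(\tau),0).
\end{align*}

\begin{thm}[Monotonicity formula]\label{thm:mono}
With $\alpha$ from \eqref{eq:alpha}, the function
\begin{align*}
\Phi(\tau):=\tau^{-\alpha}\big[(1+\kappa)e(\tau)-W(\tau)^2/\tau\big]
\end{align*}
is nondecreasing on $(0,T]$. Moreover,
\begin{align}\label{eq:holder}
e(\tau)\le(1+\kappa)\,(\tau/T)^\alpha\,\ent(\mu(0))\qquad\text{for }0<\tau\le T.
\end{align}
\end{thm}

\begin{proof}
The function $W$ is Lipschitz continuous by the triangle inequality. For $h\searrow0$,
\begin{align*}
\flow^{\sqrt\kappa h}V(\tau)-V(\tau+h)=h\,(\M+\sqrt\kappa\,\M_0)p_x+O(h^2)\qquad\text{in }H^\infty,
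\end{align*}
where the right-hand side is evaluated at time $T-\tau$. For $m\in[1,\kappa]$ one has
\begin{align*}
(m+\sqrt\kappa)^2-(1+\sqrt\kappa)^2m=(m-1)(m-\kappa)\le0 .
\end{align*}
Applying this to the eigenvalues of $\M_0^{-1/2}\M\M_0^{-1/2}$, we find
\begin{align*}
\|(\M+\sqrt\kappa\,\M_0)p_x\|_{V(\tau)}^2\le(1+\sqrt\kappa)^2\int_\Omega p_x^\tT\M p_x\dd x=(1+\sqrt\kappa)^2e'(\tau).
\end{align*}
Join $\flow^{\sqrt\kappa h}V(\tau)$ to $V(\tau+h)$ by a segment. This gives
\begin{align*}
W(\tau+h)\le\W\big(\flow^{\sqrt\kappa h}V(\tau),0\big)+h(1+\sqrt\kappa)\sqrt{e'(\tau)}+O(h^2).
\end{align*}
We square this inequality and insert \eqref{eq:evi}. At almost every $\tau$, the result is
\begin{align}\label{eq:key}
\tfrac12(W^2)'+\sqrt\kappa\,e\le(1+\sqrt\kappa)\,W\sqrt{e'} .
\end{align}
Now $2\sqrt\kappa=\alpha(1+\kappa)$ and $(1+\sqrt\kappa)^2=(1+\alpha)(1+\kappa)$. By Young's inequality, the right-hand side of \eqref{eq:key} is at most $\frac{1+\alpha}{2\tau}W^2+\frac{1+\kappa}2\tau e'$. Hence
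\begin{align*}
\tau^{1+\alpha}\Phi'=(1+\kappa)(\tau e'-\alpha e)-(W^2)'+\frac{1+\alpha}\tau W^2\ge0 .
\end{align*}
Finally, $\M\M_0^{-1}\M\le\kappa\M$. Using the solution itself as a path, we get $W^2\le\kappa\tau e$. Therefore $\tau^{-\alpha}e(\tau)\le\Phi(\tau)\le\Phi(T)\le(1+\kappa)T^{-\alpha}\ent(\mu(0))$.
\end{proof}

\section{Existence of global smooth solutions}\label{sec:global}

\subsection{Below the threshold}

\begin{prop}[\emph{A priori} estimate]\label{prop:apriori}
In the setting of Theorem \ref{thm:mono}, let $\kappa<\kappa_*$. Then
\begin{align}\label{eq:apriori}
\|\mu_x(T)\|^2\le\frac C{\sqrt T}\Big(1+\frac{\ent(\mu(0))}{\sqrt T}\Big)^{\frac1{2\alpha-1}},
\end{align}
where $C$ depends only on $\kappa$, $c_f$ and the bounds in (P1) for $\M$.
\end{prop}

\begin{proof}
Note that $\alpha>\frac12$. We may assume that $\tau:=Y_1(T)^{-2}\le T$, since otherwise $Y_1(T)\le T^{-1/2}$. By \eqref{eq:leray}, $Y_1(t)^{-2}\le Y_1(T)^{-2}+2C(T-t)$. So $Y_1\ge c\,\tau^{-1/2}$ on $[T-\tau,T]$. From \eqref{eq:diss} and \eqref{eq:holder},
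\begin{align*}
c'\tau^{1/2}\le e(\tau)\le(1+\kappa)(\tau/T)^\alpha\ent(\mu(0)).
\end{align*}
This means $(\sqrt T\,Y_1(T))^{2\alpha-1}\le C\,\ent(\mu(0))/\sqrt T$.
\end{proof}

\begin{thm}[Global regularity]\label{thm:global}
Let $f$ satisfy (F), let $\M_0$ be a reference mobility, and let $\M$ be admissible with $\M_0\le\M\le\kappa\M_0$ for some $\kappa<7+4\sqrt3$.
\begin{enumerate}[(a)]
\item For every regular datum, \eqref{eq:pde} has a unique classical solution on $[0,\infty)$.
\item For every measurable $\mu^0:\Omega\to S$ with $\ent(\mu^0)<\infty$, there is a weak solution with $\mu(0)=\mu^0$ that is smooth on $(0,\infty)\times\Omega$ and satisfies \eqref{eq:apriori} for all $T>0$.
\item If $S=\R^n$, then every bounded weak solution is smooth for $t>0$. If its datum lies in $\zref+H^1$, it is the only bounded weak solution with that datum.
\end{enumerate}
\end{thm}

\begin{proof}
Part (a) follows from Proposition \ref{prop:apriori} and Lemma \ref{lem:local}(c).

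(b) Let $\mathbf G_\eps$ be the heat kernel. The data $(1-\eps)\mathbf G_\eps*\mu^0+\eps\zref$ are regular and converge to $\mu^0$ in $\zref+L^2$. By Jensen's inequality, their energy is at most $\ent(\mu^0)$. For the corresponding solutions, \eqref{eq:diss} bounds $\mu-\zref$ in $L^\infty_tL^2$, $\mu_x$ in $L^2_tL^2$ and $\mu_t$ in $L^2_tH^{-1}$. On compact subintervals of $(0,\infty)$, estimate \eqref{eq:apriori} bounds $\mu-\zref$ in $H^1\subset L^\infty$, and Lemma \ref{lem:local}(b) then bounds all derivatives. A subsequence converges to the desired solution.

(c) Let $\mu$ be a bounded weak solution. Since $\mu(t)\in\zref+H^1$ for almost all $t$, it suffices to assume $\mu(0)\in\zref+H^1$ and to show that $\mu$ equals the solution $\tilde\mu$ from (b). By \eqref{eq:leray} and \eqref{eq:apriori}, $\tilde\mu-\zref$ lies in $L^\infty_tH^1\cap L^2_tH^2$ on bounded time intervals. In particular, $\tilde\mu_x\in L^2_tL^\infty$ and $\tilde\mu_t\in L^2_tL^2$.

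We use the relative entropy method, cf.\ \cite{GHJ}. Put $\pi=p-\tilde p$ and $R=\int_\Omega[f(\mu)-f(\tilde\mu)-\tilde p\cdot(\mu-\tilde\mu)]\dd x$. As both solutions are bounded, $|\pi|$ is comparable to $|\mu-\tilde\mu|$, and $R$ is comparable to $\|\pi\|^2$. By the chain rule,
\begin{align*}
R'&=-\int_\Omega\pi_x\cdot\big(\M(\mu)p_x-\M(\tilde\mu)\tilde p_x\big)\dd x+\int_\Omega\big(\pi-\nabla^2f(\tilde\mu)(\mu-\tilde\mu)\big)\cdot\tilde\mu_t\dd x\\
&\le-c\|\pi_x\|^2+C\|\tilde\mu_x\|_\infty\|\pi\|\|\pi_x\|+C\|\tilde\mu_t\|\|\pi\|\big(\|\pi\|+\|\pi_x\|\big)\\
&\le C\big(1+\|\tilde\mu_x\|_\infty^2+\|\tilde\mu_t\|^2\big)R .
\end{align*}
Gronwall's lemma gives $R=0$.
\end{proof}

\subsection{Two applications}

\begin{cor}[Maxwell--Stefan system]\label{cor:MS}
Consider \eqref{eq:MS} for any number of species, and assume that
\begin{align*}
\max_{i\ne j}d_{ij}<(7+4\sqrt3)\min_{i\ne j}d_{ij}.
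\end{align*}
Then all classical solutions on the line or on the circle are global. On the circle, or on a bounded interval with no-flux conditions, every measurable datum with values in the simplex has a global solution that is smooth for $t>0$.
\end{cor}

\begin{proof}
By Sections \ref{ssec:ind} and \ref{ssec:MS}, Theorem \ref{thm:global} applies. On the circle, every datum has finite energy. The interval is reduced to the circle by scaling and even reflection. Indeed, the approximate solutions in the proof of (b) are then even, by uniqueness.
\end{proof}

The second application concerns degenerate mobilities with an arbitrary convex energy.

\begin{cor}[Regularity criterion]\label{cor:crit}
Let $K\subset\R^n$ be a compact cuboid with $\zref\in\inn K$. Let $f$ and $\M$ be smooth near $K$, with $\nabla^2f>0$. Suppose that $\M_0\le\M\le\kappa\M_0$ on $K$, for a constant positive definite matrix $\M_0$ and some $\kappa<\kappa_*$. Then every weak solution with values in $K$ is smooth for $t>0$.
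\end{cor}

\begin{proof}
Apply Lemma \ref{lem:ext} with $N'=K$ and $\mu=\mathrm{id}$ to extend $f|_K$ to $\R^n$. Glue $\M$ to $\M_0$ in a small neighbourhood of $K$. After a slight change of $\M_0$ and $\kappa$, Theorem \ref{thm:global}(c) applies by Section \ref{ssec:const}.
\end{proof}

For instance, take the mobility $\M=\operatorname{diag}(z_j(1-z_j))$ of \cite[Section 6]{ZM}. Every weak solution of \eqref{eq:pde} with values in $[0.02,0.98]^n$ is smooth for $t>0$, however strong the coupling in $f$ is. For the Wasserstein mobility $\M=\operatorname{diag}(z_j)$, the same holds if each density is positive and varies by a factor of at most $13$.

\subsection{At the threshold}

\begin{prop}[Borderline case]\label{prop:border}
For the systems in $\mathcal G_{\kappa_*}$, all classical solutions are global.
\end{prop}

\begin{proof}
Here $\M_0=\Id$, $\alpha=\frac12$ and $W=\|V\|$. Suppose that $T_*<\infty$.

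\noindent\underline{Step 1:} A gain from uniform convexity.\\
Fix $T<T_*$. We have
\begin{align*}
\tfrac12(W^2)'=-\int_\Omega V\cdot\M p_x\dd x,\qquad e+\tfrac{c_f}2\|V_x\|^2\le\int_\Omega p\cdot V_x\dd x=-\int_\Omega V\cdot p_x\dd x .
\end{align*}
So \eqref{eq:key} holds with the additional term $\frac12\sqrt\kappa\,c_f\|V_x\|^2$ on the left. Consequently $\Phi'\ge c_f\tau^{-3/2}\|V_x\|^2$, while $0\le\Phi\le CT^{-1/2}$. Let $T\nearrow T_*$ along a sequence for which $\mu(T)$ has a weak limit $\mu^*$ in $\zref+L^2$. By Fatou's lemma and \eqref{eq:holder},
\begin{align}\label{eq:gain}
\int_0^{T_*}\frac{\|\mu(T_*-\tau)-\mu^*\|^2}{\tau^{3/2}}\dd\tau<\infty,\qquad\int_{T_*-\tau}^{T_*}Y_1\dd t\le C\tau^{1/2}.
\end{align}

\noindent\underline{Step 2:} Rescaling.\\
By the second bound, there are $\tau_j\searrow0$ with $Y_1(T_*-\tau_j)\le C\tau_j^{-1/2}$. The functions $\mu^j(t,x):=\mu(T_*+\tau_jt,\sqrt{\tau_j}x)$ solve \eqref{eq:pde} on $[-1,0)\times\Omega_j$, where $\Omega_j=\tau_j^{-1/2}\Omega$. From now on, the $Y_k$ refer to $\mu^j$. The inequalities in Lemma \ref{lem:local}(a) are scale invariant, and all derivatives of $\bL$ are bounded, so their constants do not depend on $j$.

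Since $Y_1(-1)\le C$, estimate \eqref{eq:leray} and Lemma \ref{lem:local}(b) give a fixed interval $I\subset(-1,0)$ on which all $Y_k$ are bounded uniformly in $j$. Hence so is $\|\mu^j_{tt}\|$. By the first bound in \eqref{eq:gain}, $\mu^j$ differs from a function of $x$ alone by $o(1)$ in $L^2(I;L^2)$. Interpolation in time provides $t_j\in I$ with $\|\mu^j_t(t_j)\|\to0$.

At time $t_j$, the flux $J=\bL(\mu^j)\mu^j_x$ satisfies
\begin{align*}
\|J\|_\infty^2\le2\|J\|\|J_x\|+\|J\|^2/|\Omega_j|\to0 .
\end{align*}
Thus $\|\mu^j_x\|_\infty\to0$. From $\bL\mu^j_{xx}=J_x-\dff\bL[\mu^j_x]\mu^j_x$ we infer that $Y_2(t_j)\to0$.

As long as $Y_1\le Y_1(t_j)+1$ and $Y_2\le1$, estimate \eqref{eq:higher} gives $Y_1'\le CY_2^{1/2}$ and $Y_2'\le CY_2$. For large $j$, both bounds therefore persist on all of $[t_j,0)$. This contradicts Lemma \ref{lem:local}(c).
\end{proof}

\section{Formation of singularities above the threshold}\label{sec:sharp}
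Throughout this section $\kappa>\kappa_*$, so that $\alpha<\frac12$. We fix
\begin{align*}
\gamma\in(\alpha,\tfrac12),\qquad b_0:=\frac{1+\gamma}2 .
\end{align*}

\subsection{Setting and basic properties}
We look for a potential $V$ and a pressure $p$ such that $V_t=\M p_x$ and $p=\nabla f(V_x)$. The second relation will come from Lemma \ref{lem:ext}. The first is governed by the quadratic form
\begin{align*}
\Theta(J,G):=(J-G)\cdot(\kappa G-J)=(1+\kappa)J\cdot G-|J|^2-\kappa|G|^2 .
\end{align*}

\begin{lemma}[Recovering the mobility]\label{lem:mob}
On the open set $\{\Theta>0\}\subset\R^n\times\R^n$ there is a smooth field $\mathsf M(J,G)$ of symmetric matrices with $\Id<\mathsf M<\kappa\Id$ and $\mathsf MG=J$.
\end{lemma}

\begin{proof}
Put $E=J-\frac{1+\kappa}2G$. Then $\Theta>0$ means $|E|<\frac{\kappa-1}2|G|$. At a given point, take $\mathsf M=\frac{1+\kappa}2\Id+\frac{|E|}{|G|}\mathsf R$, where $\mathsf R$ is a symmetric orthogonal matrix with $|E|\mathsf RG=|G|E$. At nearby points, the error $y=J-\mathsf MG$ is removed by adding $|G|^{-2}(yG^\tT+Gy^\tT)-|G|^{-4}(y\cdot G)GG^\tT$. The conditions on $\mathsf M$ are convex, so a partition of unity completes the proof.
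\end{proof}

On $\HH:=\{(t,x):t\le0\}\setminus\{(0,0)\}$ we put
\begin{align*}
\varrho:=\sqrt{x^2-t},\qquad s:=\log\varrho^2,\qquad\xi:=x/\varrho .
\end{align*}
The coordinates $q=(s,\xi)$ identify $\HH$ with the strip $\R\times[-1,1]$, and parabolic dilations become translations in $s$. The symbols $\partial_t$ and $\partial_x$ keep their original meaning:
\begin{align}\label{eq:fields}
\varrho^2\partial_t=-\partial_s+\tfrac12\xi\partial_\xi,\qquad\varrho\,\partial_x=2\xi\partial_s+(1-\xi^2)\partial_\xi .
\end{align}
For a pair of points $q,q'$ we write $r:=s-s'$. The pair is \emph{vertical} if $x=x'$, that is, if $\xi'=e^{r/2}\xi$. A function of $(q,q')$ is \emph{invariant} if it depends only on $(r,\xi,\xi')$. For such functions, $\varrho$, $\partial_t$ and $\partial_x$ refer to the first point.

\begin{definition}[Blocks]
A \emph{block} is a pair $(V,p)$ of smooth compactly supported maps $\HH\to\R^m$, for any $m$. Its \emph{margin} and its \emph{kernel} are
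\begin{align*}
\sigma(\xi):=\int_\R\varrho^2\,\Theta(V_t,p_x)\dd s,\qquad K(q,q'):=\int_\R V_x(s-\theta,\xi)\cdot p(s'-\theta,\xi')\dd\theta .
\end{align*}
\end{definition}

If the components of two blocks are concatenated, their margins and their kernels add up. The next lemma shows that a kernel costs little margin if it has an $x$-primitive that varies slowly in time.

\begin{lemma}[Kernels of small cost]\label{lem:cheap}
Let $U(q,q')$ be smooth and vanish for large $|r|$, and let $U/\varrho$ be invariant. Suppose that for some $\delta>0$,
\begin{align}\label{eq:cost}
\int_\R\big|\varrho\,\partial_t\partial_{q'}^\iota U(s,\xi,q')\big|^2\dd s\le\delta^2
\end{align}
for all $\xi$ and $q'$ and all derivatives $\partial_{q'}^\iota$ in $(s',\xi')$ of order at most six. Then there are blocks with a common compact support whose kernels converge to $U_x$ in $C^\infty$ and whose margins are at least $-C\delta$. The constant $C$ depends only on $\kappa$.
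\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty((-1,1))$ with $\int\chi^2=1$. For $q'\in[-1,1]^2$, expand
\begin{align*}
\chi(s')U(q,q')=\sum_{j\in\mathbb N_0^2}V_j(q)\,T_j(q'),
\end{align*}
where the $T_j$ are products of Chebyshev polynomials. The series converges in $C^\infty$, and the $V_j$ have a common compact support. Put $p_j:=\chi T_j$, so that $|\varrho\,\partial_xp_j|\le C(1+|j|)^2$. The $V_j$ are Fourier cosine coefficients. Six integrations by parts, Minkowski's inequality and \eqref{eq:cost} therefore give
\begin{align*}
\sup_\xi\|\varrho\,\partial_tV_j\|_{L^2(\dn s)}\le C\delta(1+|j|)^{-6}.
\end{align*}
With $\lambda_j^2:=(1+|j|)^8/\delta$, the scalar block $(\lambda_jV_j,p_j/\lambda_j)$ has margin at least $-C\delta(1+|j|)^{-4}$, which is summable. The kernels of these blocks add up to $\int_\R\chi(s'-\theta)^2U_x(q,q')\dd\theta=U_x$. Finite partial sums give the required blocks.
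\end{proof}

The following profile describes the almost extremal trajectory.

\begin{lemma}[The profile]\label{lem:profile}
There are $\phi\in C_c^\infty(\R)$ with $\|\phi\|=1$ and constants $A_1,A_2>0$ with $A_1+A_2=b_0$ such that the following holds for $\nu:=\|\phi'\|^2$ and $\Gamma(r):=\int_\R\phi(\theta+r)\phi(\theta)\dd\theta$.
\begin{enumerate}[(a)]
\item $b_0^2-\nu>\alpha\,(b_0^2+\nu)$.
\item The function
\begin{align*}
\vartheta(r):=1-\frac{(e^{b_0r}\Gamma(r))'}{A_1e^{\gamma r}+A_2}
\end{align*}
is positive for $r\ne0$, and $\vartheta(0)=\vartheta'(0)=0<\vartheta''(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta:=b_0-\gamma$ and $\nu_0:=b_0\delta$. For any $\phi$, one has $\Gamma(0)=1$, $\Gamma'(0)=0$ and $\Gamma''(0)=-\nu$. Hence the choice
\begin{align*}
A_1:=\frac{b_0^2-\nu}\gamma,\qquad A_2:=b_0-A_1=\frac{\nu-\nu_0}\gamma
\end{align*}
ensures $\vartheta(0)=\vartheta'(0)=0$. Up to a positive factor, $\vartheta$ equals $A_1+A_2e^{-\gamma r}-g(r)$, where $g(r):=e^{-\gamma r}(e^{b_0r}\Gamma)'$.

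Consider first the normalized Gaussian $\phi=\mathrm{const}\cdot e^{-\nu_0s^2}$. Then $\Gamma=e^{-\nu_0r^2/2}$, $\nu=\nu_0$, $A_1=b_0$ and $A_2=0$. Since $b_0^2-\nu_0=\gamma b_0$ and $b_0^2+\nu_0=b_0$, property (a) is just $\gamma>\alpha$. Moreover,
\begin{align*}
g(r)=b_0(1-\delta r)\,e^{\delta r}\,e^{-\nu_0r^2/2}.
\end{align*}
Because $(1-\delta r)e^{\delta r}\le1$, this function has the strict, nondegenerate global maximum $b_0$ at $r=0$. It tends to zero at infinity.

Now truncate and normalize a slightly narrower Gaussian. In this way $\nu-\nu_0$ is positive and arbitrarily small, and $g$ changes arbitrarily little in $C^2(\R)$. Then $A_1,A_2>0$ and (a) persists. Property (b) holds near $r=0$ because of the second derivative, and elsewhere because $A_1>g$.
\end{proof}

\subsection{Construction of a convex kernel}

\begin{prop}[A convex kernel with positive margin]\label{prop:kernel}
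There are $F,P\in C^\infty([-1,1])$, a smooth invariant function $K$ that vanishes for large $|r|$, and constants $c,\sigma_0>0$ with the following properties.
\begin{enumerate}[(a)]
\item The function $B(q,q'):=F(\xi)+P(\xi')-K(q,q')$ vanishes on the diagonal and satisfies $B\ge c\min\{1,|q-q'|^2\}$.
\item $K$ is a $C^\infty$ limit of kernels of blocks with a common compact support and with margins at least $\sigma_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\operatorname{supp}\phi\subset(-R/2,R/2)$, so that $\vartheta(r)=1$ for $|r|\ge R$. The construction involves parameters $\eps$, $k$, $A$ and $N$, which are chosen in this order.

\noindent\underline{Step 1:} The main block.\\
Fix a smooth function $a_1$ with $a_1(\xi)=|\xi|^{-\gamma}$ for $|\xi|\ge1$ and $a_1\ge1$ on $[-1,1]$. Fix a smooth $\eta_1:\R\to[-1,1]$ that equals $1$ on $[-1,1]$ and $-1$ outside $[-2,2]$. For $0<\eps<1$, put
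\begin{align*}
a(\xi):=\eps^{-\gamma}a_1(\xi/\eps),\qquad\eta(\xi):=\eta_1(\xi/\eps),\qquad b(\xi):=\frac12-\frac{\xi a'(\xi)}{2a(\xi)} .
\end{align*}
Then $a\ge1$ on $[-1,1]$, and $b=b_0$ for $|\xi|\ge\eps$. We define a block with two components by
\begin{align*}
V&:=u\,(\cos kx,\sin kx),&u&:=\varrho\,a\,\phi(s),\\
p&:=\frac wk\,(-\sin kx,\cos kx),&w&:=\frac a{\sqrt\kappa\,\varrho}\big(b\,\phi(s)+\eta\,\phi'(s)\big).
\end{align*}
By \eqref{eq:fields}, $-u_t=\varrho^{-1}a\,(b\phi+\phi')$. Since $\Theta(V_t,p_x)=\Theta(-u_t,w)-\kappa w_x^2/k^2$, the margin is
\begin{align*}
\sigma=a^2\Big[\frac2\alpha(b^2+\eta\nu)-2b^2-(1+\eta^2)\nu\Big]-O_\eps(k^{-2}).
\end{align*}
If $\eta=1$, the bracket is at least $2(\alpha^{-1}-1)\nu$, whatever the value of $b$. If $b=b_0$ and $\eta=-1$, it is positive by Lemma \ref{lem:profile}(a). The bracket is concave in $\eta$, and $b=b_0$ wherever $\eta\ne1$. Hence there is $\sigma_0>0$, \emph{independent of $\eps$}, such that $\sigma\ge3\sigma_0$ as soon as $k\ge k(\eps)$.

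Let $K_1$ be the kernel of this block. It vanishes for $|r|\ge R$. On vertical pairs, $V_x(q)\cdot p(q')=u(q)w(q')$. So $K_1$ coincides there with
\begin{align*}
K_0(r,\xi):=\kappa^{-1/2}e^{r/2}a(\xi)a(\xi')\big[b(\xi')\Gamma(r)-\eta(\xi')\Gamma'(r)\big],\qquad\xi'=e^{r/2}\xi,
\end{align*}
which is independent of $k$ and defined for all $(r,\xi)\in\R^2$.

\noindent\underline{Step 2:} Convexity on vertical pairs.\\
Put $F:=\kappa^{-1/2}A_1a^2$ and $P:=\kappa^{-1/2}A_2a^2$. Then $F(\xi)+P(\xi')\ge\kappa^{-1/2}b_0$ on $[-1,1]^2$. Consider the defect
\begin{align*}
\Delta(r,\xi):=\big(F(\xi)+P(e^{r/2}\xi)\big)\big(1-\vartheta(r)\big)-K_0(r,\xi).
\end{align*}
It vanishes for $|r|\ge R$. It also vanishes if $|\xi|$ and $|\xi'|=e^{r/2}|\xi|$ are at least $2\eps$, for then both terms equal $\kappa^{-1/2}|\xi'|^{-2\gamma}(e^{b_0r}\Gamma)'$. By scaling,
\begin{align}\label{eq:defect}
\Delta(r,\xi)=\eps^{-2\gamma}\Delta_1(r,\xi/\eps)
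\end{align}
with a function $\Delta_1\in C_c^\infty(\R^2)$ that depends neither on $\eps$ nor on $k$.

Let $\chi_1$ be smooth, equal to one on $(-\infty,R]$ and to zero on $[R+1,\infty)$. Define
\begin{align*}
U_1(q,q'):=\chi_1(r)\int_0^x\Delta\big(s(t,y)-s',\,\xi(t,y)\big)\dd y .
\end{align*}
The integrand vanishes near $(t,y)=(0,0)$, so $U_1$ is smooth. The quotient $U_1/\varrho$ is invariant. Since $s(t,y)\le s(t,x)$ for $|y|\le|x|$, it is supported in $-R\le r\le R+1$.

To estimate $U_1$, we may take $s'=0$. The integrand then lives where $\varrho(t,y)$ is comparable to one and $|y|\le C\eps$. By \eqref{eq:defect} and \eqref{eq:fields}, it is $O(\eps^{-2\gamma})$ together with its derivatives in $t$ and $s'$, because $\partial_t$ involves $\partial_\xi$ only through $\xi\partial_\xi$. It does not depend on $\xi'$. Therefore $U_1$ satisfies \eqref{eq:cost} with
\begin{align*}
\delta=C\eps^{1-2\gamma},
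\end{align*}
and $\partial_xU_1-\Delta$ is $O(\eps^{1-2\gamma})$ and supported in $R\le r\le R+1$. This is where $\gamma<\frac12$ is used. We fix $\eps$ so small that Lemma \ref{lem:cheap} provides margins at least $-\sigma_0$, and that $|\partial_xU_1-\Delta|\le\frac12\kappa^{-1/2}b_0$. Then we fix $k\ge k(\eps)$.

Put $B_1:=F(\xi)+P(\xi')-K_1-\partial_xU_1$. On vertical pairs with $|r|\le R$ we have $B_1=(F+P)\vartheta(r)$. On the other vertical pairs, and on all pairs with $|r|\ge R+1$, we have $B_1\ge\frac12\kappa^{-1/2}b_0$.

\noindent\underline{Step 3:} Convexity on all pairs.\\
The invariant function $\zeta:=(x-x')/\varrho(q')=e^{r/2}\xi-\xi'$ vanishes exactly on the vertical pairs. On the diagonal, $B_1$ and its vertical derivative are zero. Hence $\dn_qB_1=h(\xi')\,\dn_q\zeta$ there, with a smooth function $h$. Let $\psi\in C_c^\infty(\R;[0,1])$ equal one on the range of $\zeta$ over $\{|r|\le R+1\}$, and set
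\begin{align*}
\Psi:=\psi(\zeta)\big(A\zeta^2-h(\xi')\zeta\big)\ge-\frac{\|h\|_\infty^2}{4A}.
\end{align*}
We claim that $B_1+\Psi\ge c\min\{1,|q-q'|^2\}$ for large $A$. The function $B_1-h\zeta$ vanishes to first order on the diagonal, and its Hessian in $q$ is positive on the kernel of $\dn_q\zeta$. So the claim holds for one value of $A$ in an invariant neighbourhood of the diagonal, and then for all larger $A$ in the same neighbourhood. Outside this neighbourhood, $B_1$ has a positive lower bound where $|r|\ge R+1$ or where $|\zeta|$ is small. On the remaining set, $B_1$ is bounded and $\Psi\to\infty$ uniformly as $A\to\infty$. This proves the claim. We fix such an $A$, with $\Psi\ge-\frac14\kappa^{-1/2}b_0$ in addition.

For fixed $q'$, the function $\Psi$ depends on $x$ alone. Let $\chi_2\in C_c^\infty(\R;[0,1])$ equal one on $[-1,1]$. For $N>R+1$, put
\begin{align*}
U_2(q,q'):=-\chi_2(r/N)\int_0^x\Psi(y,q')\dd y .
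\end{align*}
The integral is independent of $t$, and it is $O(|x|)=O(\varrho)$ together with all its derivatives in $q'$. Thus $\varrho\,\partial_t\partial_{q'}^\iota U_2$ is $O(1/N)$ and is supported in an $s$-interval of length $O(N)$. So \eqref{eq:cost} holds with $\delta=CN^{-1/2}$. Moreover, $\partial_xU_2=-\chi_2(r/N)\Psi+O(1/N)$, with an error supported in $|r|\ge N$.

For large $N$, the kernel $K:=K_1+\partial_xU_1+\partial_xU_2$ therefore satisfies (a). Property (b) follows by concatenating the main block with the blocks that Lemma \ref{lem:cheap} provides for $U_1$ and $U_2$.
\end{proof}

\subsection{Passage to finitely many components}
The integral in the definition of a kernel represents a continuum of dilated copies of the block. We now replace it by a finite sum.

\begin{prop}[A discretely self-similar map]\label{prop:dss}
There are $\Lambda>0$, $m\in\mathbb N$, a smooth map $V:\HH\to\R^m$ and a uniformly convex $f_0\in C^\infty(\R^m)$ with bounded derivatives of all orders $\ge2$, such that:
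\begin{enumerate}[(a)]
\item $V/\varrho$ is $\Lambda$-periodic in $s$;
\item $V_x$ is an embedding of the annulus $\Sigma:=(\R/\Lambda\Z)\times[-1,1]$;
\item $\Theta\big(V_t,\partial_x\nabla f_0(V_x)\big)>0$ on $\HH$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\Lambda$ so that the blocks in Proposition \ref{prop:kernel}(b) are supported in $|s|<\Lambda/4$. For such a block, let $V^\theta:=e^{\theta/2}V(s-\theta,\xi)$ and $p^\theta:=p(s-\theta,\xi)$. This dilation translates each of $V_x$, $p$, $\varrho V_t$ and $\varrho p_x$ by $\theta$. Given $l\in\mathbb N$, concatenate the $l$ pairs
\begin{align*}
\sqrt{\Lambda/l}\,\sum_{j\equiv j_0\ (\mathrm{mod}\ l)}\big(V^{j\Lambda/l},\,p^{j\Lambda/l}\big),\qquad j_0=1,\dots,l .
\end{align*}
The terms in each sum have disjoint supports. For the resulting maps, $\varrho^2\Theta(V_t,p_x)$ is a Riemann sum for the margin, and $V_x(q)\cdot p(q')$ is a Riemann sum for the $\Lambda$-periodization of the kernel. Both converge in $C^\infty$ as $l\to\infty$.

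We regard $B|_{\{|r|\le\Lambda/2\}}$ as a smooth function on $\Sigma\times\Sigma$. A diagonal choice gives pairs $(V_i,p_i)$, with $V_i/\varrho$ and $p_i$ periodic, such that $\varrho^2\Theta(\partial_tV_i,\partial_xp_i)\ge\sigma_0/2$ and, with $\mu_i:=\partial_xV_i$,
\begin{align}\label{eq:conv}
F(q)-F(q')-p_i(q')\cdot\big(\mu_i(q)-\mu_i(q')\big)\longrightarrow B(q,q')\qquad\text{in }C^\infty(\Sigma\times\Sigma).
\end{align}
Here we have used that $B(q',q')=0$.

Since $B$ vanishes to first order on the diagonal, the one-forms $\dn F-p_i\cdot\dn\mu_i$ tend to zero in $C^\infty$. Since the mixed second derivative of $B$ on the diagonal is nondegenerate, $\mu_{i_0}$ is an immersion for some $i_0$. So there are smooth maps $\hat p_i\to0$ on $\Sigma$ with $\hat p_i\cdot\dn\mu_{i_0}=\dn F-p_i\cdot\dn\mu_i$. Put
\begin{align*}
V:=(V_i,\lambda V_{i_0}),\qquad p:=(p_i,\hat p_i/\lambda),\qquad\mu:=V_x .
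\end{align*}
If first $\lambda>0$ is small and then $i$ is large, we still have $\Theta(V_t,p_x)>0$. Now $p\cdot\dn\mu=\dn F$ holds exactly. Thus the left-hand side of \eqref{eq:breg} vanishes to first order on the diagonal, and by \eqref{eq:conv} it is $C^2$-close to $B$. Hence \eqref{eq:breg} holds on $\Sigma$. Adding \eqref{eq:breg} to its transpose gives $(p(q)-p(q'))\cdot(\mu(q)-\mu(q'))\ge2c\,d(q,q')^2$, so $\mu$ is an embedding.

Finally, extend $\mu$, $p$ and $F$ smoothly across $\partial\Sigma$, and correct the tangential part of $p$ outside $\Sigma$ so that $p\cdot\dn\mu=\dn F$ remains true. By continuity of the Hessian and compactness, \eqref{eq:breg} holds on a slightly larger annulus, with a smaller $c$. Lemma \ref{lem:ext} yields $f_0$ with $\nabla f_0(\mu)=p$ on $\Sigma$.
\end{proof}

\subsection{Localization in space}
It remains to cut off $V$ and to define the mobility. Together with Section \ref{sec:global}, this determines the threshold exactly.

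\begin{thm}[Sharp threshold]\label{thm:sharp}
Let $\Omega$ be the line or the circle, and let $\kappa\ge1$. All classical solutions of all systems in $\mathcal G_\kappa$ are global if and only if
\begin{align*}
\kappa\le7+4\sqrt3 .
\end{align*}
For every larger $\kappa$, some system in $\mathcal G_\kappa$ has a bounded classical solution $\mu$ on $[-1,0)$ for which $\|\mu_x(t)\|^2$ is comparable to $|t|^{-1/2}$. This solution extends smoothly to $t=0$ for $x\ne0$, and $\mu(0,x)$ has no one-sided limits as $x\to0$.
\end{thm}

\begin{proof}
For $\kappa\le\kappa_*$ we have $\mathcal G_\kappa\subset\mathcal G_{\kappa_*}$, and Proposition \ref{prop:border} applies. Let $\kappa>\kappa_*$, and take $V$ and $f_0$ from Proposition \ref{prop:dss}. Let $\chi(x)$ be smooth, equal to one for $|x|\le1$ and to zero for $|x|\ge2$.

We add components $y$ that record the position $(t,x)$. On the circle, let $y:=Ne^{-\sqrt\kappa t}(\cos x,\sin x)$. On the line, let $y_j:=N\,\mathbf G_{\sqrt\kappa(t+2)}(x-j)$ for $j=-1,0,1$. In both cases $y_t=\sqrt\kappa\,y_{xx}$, and $(t,x)$ is a smooth function of $y$; on the line, this is seen by taking logarithms. In particular, $y_x\ne0$. For $-1\le t\le0$ and $z=(z',z'')$, define
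\begin{align*}
\mu:=\big((\chi V)_x,\,y\big),\qquad J:=\big(\chi V_t,\,\sqrt\kappa\,y_x\big),\qquad f(z):=f_0(z')+\tfrac12|z''|^2,\qquad p:=\nabla f(\mu).
\end{align*}
Then $\mu_t=J_x$, and $\mu(t)\in H^\infty$ for $t<0$. The new components contribute $\sqrt\kappa(\sqrt\kappa-1)^2|y_x|^2$ to $\Theta(J,p_x)$. We choose $N$ so large that $\Theta(J,p_x)>0$ on the compact set where $1\le|x|\le2$.

The range of $\mu$ is bounded. We claim that every point $z$ of its closure has a neighbourhood with a smooth symmetric field $\Id<\M<\kappa\Id$ such that $\M(\mu)p_x=J$ whenever $\mu$ lies in that neighbourhood. The value $z''$ determines a point $(t_0,x_0)$, or else $\Omega=\R$ and $z''=0$, which corresponds to $|x_0|=\infty$. Values of $\mu$ near $z$ are attained only near that point. There are three cases.
\begin{itemize}
\item If $|x_0|>2$, take $\M=\sqrt\kappa\,\Id$.
\item If $1\le|x_0|\le2$, the matrix $\mathsf M(J,p_x)$ of Lemma \ref{lem:mob} is a smooth function of $(t,x)$, and hence of $z''$.
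\item If $|x_0|<1$, the matrix $\mathsf M\big(\varrho V_t,\varrho\,\partial_x\nabla f_0(V_x)\big)$ is a smooth function on $\Sigma$. By Proposition \ref{prop:dss}(b), it extends to a smooth function of $z'$. Take its direct sum with $\sqrt\kappa\,\Id$.
\end{itemize}
We glue these fields, and the constant field $\sqrt\kappa\,\Id$ away from the closure of the range, by a partition of unity. The result is a smooth mobility that is constant outside a compact set, with $\Id\le\M\le\kappa\Id$ and $\M(\mu)p_x=J$. Thus $\mu$ is a classical solution on $[-1,0)$ of a system in $\mathcal G_\kappa$, with $\zref=0$.

By \eqref{eq:fields}, the vector field $\varrho\,\partial_x$ has no zeros on $\Sigma$. Since $V_x$ is an embedding, $|V_{xx}|^2$ is comparable to $(x^2+|t|)^{-1}$, which gives the rate of blow-up. At $t=0$, the function $V_x$ runs through one boundary circle of the embedded annulus infinitely often as $x\searrow0$, and through the other as $x\nearrow0$.
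\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:local}}\label{app}
Near the range of a regular state, multiplication by $\nabla^2f(\mu)$ turns \eqref{eq:pde} into a system $\mathbf A^0(\mu)\mu_t=\mathbf B(\mu)\mu_{xx}+g(\mu,\mu_x)$ with smooth coefficients, symmetric positive definite $\mathbf A^0$ and $\mathbf B$, and $g(\cdot,0)=0$. Such systems are locally well posed in $\zref+H^k$ for large $k$, and higher regularity persists \cite{VH}; see also \cite{Amann}. Smooth dependence on parameters follows by applying the linear theory to difference quotients.

(a) Put $\bH(z):=\int_0^\infty e^{-\theta\bL(z)^\tT}e^{-\theta\bL(z)}\dd\theta$, so that $\bH\bL+\bL^\tT\bH=\Id$. By (P1), $\bL$ ranges in a compact set of matrices with spectrum in $[c_L,\infty)$. Hence $\bH$, $\bH^{-1}$ and $\dff\bH$ are bounded on $S$. For $Y_k:=\int_\Omega\partial_x^k\mu^\tT\bH(\mu)\partial_x^k\mu\dd x$, we have
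\begin{align*}
Y_k'=\int_\Omega\partial_x^k\mu^\tT\,\dff\bH[(\bL\mu_x)_x]\,\partial_x^k\mu\dd x-2\int_\Omega(\bH\partial_x^k\mu)_x\cdot\partial_x^k(\bL\mu_x)\dd x .
\end{align*}
The leading term is $-\|\partial_x^{k+1}\mu\|^2$. For $k=1$, the other terms are bounded by $C\int_\Omega(|\mu_x|^2|\mu_{xx}|+|\mu_x|^4)\dd x$. Since $\mu_x$ decays at infinity or has mean zero, $\|\mu_x\|_\infty^2\le2\|\mu_x\|\|\mu_{xx}\|$. Young's inequality gives \eqref{eq:leray}, and \eqref{eq:higher} for $k=1$.

For $k\ge2$, integrate by parts once in the first integral. The commutator $\partial_x^k(\bL\mu_x)-\bL\partial_x^{k+1}\mu$ is a sum of products of $j+1$ factors $\mu_x$ that carry $k-j$ further derivatives, where $1\le j\le k$. By the Gagliardo--Nirenberg inequality, such a product has $L^2$ norm at most $C\|\mu_x\|_\infty^j\|\partial_x^{k+1-j}\mu\|$. This yields \eqref{eq:higher}.

(b) If $Y_1\le A$, then \eqref{eq:leray} bounds the time integrals of $Y_2$ and of $\|\mu_x\|_\infty^2$. For $k=2$, the right-hand side of \eqref{eq:higher} is at most $C(\|\mu_x\|_\infty^2+Y_1^2)Y_2$. We apply Gronwall's lemma from a time near $t_0$ at which $Y_2$ does not exceed its mean value. This bounds $Y_2$, $\|\mu_x\|_\infty$ and the integral of $Y_3$. The higher $Y_k$ follow by induction.

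(c) Suppose that $T_*<\infty$ and that $Y_1$ is bounded. By \eqref{eq:diss}, $\mu-\zref$ is bounded in $H^1\subset L^\infty$. By (b), it is bounded in every $H^k$, so it converges in $H^\infty$ as $t\nearrow T_*$. By (P2), $u:=\ell_i(\mu)$ solves the scalar equation $u_t=(a_iu_x+u\,b_i\cdot\mu_x)_x$, whose coefficients are bounded with all derivatives. The maximum principle gives $u\ge e^{-Ct}\inf u(0)>0$. Hence the limit state is regular and the solution can be continued, a contradiction.\qed

\end{document}
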